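\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathrm m}
\newcommand{\dm}{\,\mathrm{dm}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\nn}{\mathsf n}
\newcommand{\FF}{\mathsf F}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\II}{\mathbf I}
\newcommand{\av}{\mathfrak a}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title[Gradient potentials, convexity and Ricci curvature]{Gradient potential estimates, convex domains and Ricci curvature}
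\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35J92, 35B65; Secondary 31C45, 58J05}

\begin{document}

\begin{abstract}
We prove that the gradient of a solution to an equation of $p$-Laplacean type is pointwise controlled by the linear Riesz potential of the datum, up to the boundary of any bounded convex domain, under Dirichlet or Neumann conditions. The result holds in every dimension $n\ge2$, for every $p>1$, for measure data, and for the whole class of Orlicz operators considered by Cianchi and Maz'ya. In particular, data in $L(2,1)$ produce Lipschitz solutions in planar convex domains, which is the endpoint missing from their global regularity theorem. The same estimate holds on Riemannian manifolds, with constants that depend on the geometry only through the dimension and a lower Ricci bound. In neither setting is there a uniform modulus of continuity for the gradient, so the excess decay arguments of the interior theory are not available. We replace them with a calibrated iteration on the levels of the energy density, reminiscent of the one introduced by De Filippis and Mingione for the Born--Infeld equation.
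\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Potentials without continuity, and a problem of Cianchi and Maz'ya}

This paper deals with pointwise gradient bounds for solutions to
\begin{equation}\label{eq}
-\diver A(Du)=\mu,\qquad A(\xi):=g(|\xi|)\frac{\xi}{|\xi|},
\end{equation}
in dimension $n\ge2$. Here $g\in C^1(0,\infty)$ is positive, $g(0)=0$, and
\begin{equation}\label{growth}
\alpha\le\frac{tg'(t)}{g(t)}\le\beta\quad\text{for every }t>0,\qquad\text{where }0<\alpha\le1\le\beta<\infty .
\end{equation}
The choice $g(t)=t^{p-1}$ gives the $p$-Laplacean, for any $p>1$. A central fact of nonlinear potential theory is that, in the interior of a Euclidean domain, the stress $A(Du)$ obeys the same estimate as the gradient of a solution to the Poisson equation:
\begin{equation}\label{interior}
g(|Du(x)|)\lesssim\int_0^R\frac{|\mu|(B_\varrho(x))}{\varrho^{n-1}}\frac{\dd\varrho}{\varrho}+\text{lower order terms}.
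\end{equation}
After the estimates of Kilpel\"ainen and Mal\'y \cite{km94} for $u$, gradient estimates were found by Mingione \cite{min11} for $p=2$, and by Duzaar and Mingione \cite{dm10,dm11}. The linear form \eqref{interior} for $p>2$ is due to Kuusi and Mingione \cite{km13}. The range $p\le2-1/n$ was covered by Nguyen and Phuc \cite{np20,np23} and by Dong and Zhu \cite{dz24}, and superquadratic Orlicz growth by Baroni \cite{bar15}. See \cite{lmz26} for recent work on Hessian operators.

For $p\ne2$, the proofs of \eqref{interior} rest on the $C^{1,\sigma}$-theory of the homogeneous equation, which makes the oscillation of the gradient decay from one scale to the next. There are two classical settings in which the gradient is bounded but its oscillation does not decay at any uniform rate. The first is a convex domain. For $\varepsilon>0$, the harmonic function $r^{1+\varepsilon}\cos((1+\varepsilon)\vartheta)$ has zero normal derivative on the convex sector $\{0<\vartheta<\pi/(1+\varepsilon)\}$, and its gradient has length $(1+\varepsilon)r^\varepsilon$. The second is a manifold with a lower curvature bound \cite{dpnz23}. The question in both cases is
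\begin{equation}\label{question}
\text{Lipschitz bounds for }\mu=0\quad\Longrightarrow\quad\text{Riesz potential bounds for every }\mu\,?
\end{equation}
We give a positive answer. The notation and the notion of weak solution are recalled in Section \ref{prelim}.

\subsection{Convex domains and the planar endpoint}
Let $\Omega\subset\R^n$ be open, bounded and convex. We couple \eqref{eq} with one of the conditions
\begin{equation}\label{bc}
\textnormal{(D)}\quad u=0\ \text{ on }\partial\Omega,\qquad\qquad\textnormal{(N)}\quad\langle A(Du),\nn\rangle=0\ \text{ on }\partial\Omega,
\end{equation}
where $\nn$ is the outer normal. In case (N) all data have zero total mass. Cianchi and Maz'ya \cite{cm11} proved that $\mu\in L(n,1)$ implies $Du\in L^\infty(\Omega)$, provided that $n\ge3$. In the plane they need $\mu\in L^q$ for some $q>2$, and the endpoint $L(2,1)$ was left open. Their rearrangement estimates for the gradient \cite{cm14} also require $n\ge3$. The same planar obstruction appears in the Lipschitz bounds of \cite{bm20,dfm26}, where $L(2,1)$ is replaced by the smaller spaces $L^2(\log L)^\sigma$, $\sigma>2$. As for pointwise estimates at the boundary, those in \cite{dz24} concern the Dirichlet problem in $C^{1,\mathrm{Dini}}$ domains, while those in \cite{np20} lose a small negative power of the distance from the boundary. We know of no nonlinear pointwise estimate of the type \eqref{interior} up to a general convex boundary.

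Measure data are treated by approximation, as in \cite{bg89,cm17}.

\begin{definition}[Limit solutions]\label{limit}
Let $\mu$ be a finite signed measure on $\overline\Omega$. Take $f_k\in L^\infty(\Omega)$ such that $f_k\to\mu$ and $|f_k|\to|\mu|$ weakly$^*$ as measures on $\overline\Omega$, and let $u_k$ be the weak solutions to \eqref{eq}, \eqref{bc} with data $f_k$. If $u_k$ and $Du_k$ converge almost everywhere, we denote their limits by $u$ and $Du$, and we call $u$ a limit solution.
\end{definition}

\begin{theorem}[Riesz potentials up to a convex boundary]\label{t.convex}
Let $n\ge2$, let $\Omega\subset\R^n$ be open, bounded and convex, and assume \eqref{growth}. Consider \eqref{eq} with either of the conditions in \eqref{bc}. Let $u$ be a weak solution with $\mu\in L^n(\Omega)$, or a limit solution with $\mu$ a finite measure. Then
\begin{equation}\label{main}
g(|Du(x)|)\le c\,\frac{(\diam\Omega)^n}{|\Omega|}\int_{\overline\Omega}\frac{\mathrm d|\mu|(y)}{|x-y|^{n-1}}
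\end{equation}
holds for a.e.\ $x\in\Omega$, where $c\equiv c(n,\alpha,\beta)$.
\end{theorem}

Every mapping property of the Riesz potential now transfers to the nonlinear problem. In particular, the restriction on the dimension disappears.

\begin{corollary}[The Cianchi--Maz'ya theorem in every dimension]\label{c.cm}
In the setting of Theorem \ref{t.convex}, let $u$ be a weak solution with $\mu\in L(n,1)(\Omega)$. Then $u$ is Lipschitz continuous in $\Omega$, and
\begin{equation}\label{stein}
\|Du\|_{L^\infty(\Omega)}\le g^{-1}\left(c\,\frac{(\diam\Omega)^n}{|\Omega|}\|\mu\|_{L(n,1)(\Omega)}\right),\qquad c\equiv c(n,\alpha,\beta).
\end{equation}
This includes the case $n=2$. Moreover, for limit solutions with $\mu\in L^1(\Omega)$, and for every $t>0$,
\begin{equation}\label{rearr}
g\big(|Du|^*(t)\big)\le c\,\frac{(\diam\Omega)^n}{|\Omega|}\int_t^\infty\mu^{**}(\tau)\,\tau^{1/n}\frac{\dd\tau}{\tau}.
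\end{equation}
\end{corollary}

\begin{remark}[Sharpness]
If $\Omega$ is a ball, $\mu$ is the Dirac mass at its centre and (D) holds, then the two sides of \eqref{main} are proportional. The space $L(n,1)$ is optimal already for the Laplacean \cite{cia92}. Convexity cannot be dropped, as the sectors above show when $\varepsilon<0$. Finally, some dependence on the shape of $\Omega$ is needed in case (N). Indeed, take $\Omega=(-1,1)\times(0,\varepsilon)^{n-1}$ and $\mu=\operatorname{sign}x_1$. Then $g(|Du|)=1-|x_1|$, while the integral in \eqref{main} tends to zero with $\varepsilon$.
\end{remark}

\subsection{Lower Ricci bounds}
Theorem \ref{t.convex} follows from a geometric statement. Throughout the paper,
\begin{equation}\label{geo}
\begin{cases}
X\text{ is a smooth, complete, connected Riemannian manifold of dimension }n\ge2,\\
\Ric\ge-K\text{ for some }K\ge0,\\
\partial X\text{ is either empty, or smooth with nonnegative second fundamental form.}
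\end{cases}
\end{equation}
We denote the volume measure by $\mm$. Balls are taken in $X$, so they are allowed to meet $\partial X$. The natural counterpart of the potential in \eqref{interior} is
\[
\II^f(x,R):=\int_0^R\fint_{B_\varrho(x)}|f|\dm\dd\varrho .
\]
For $p$-harmonic functions, gradient bounds under a lower Ricci bound were proved by Wang and Zhang \cite{wz11}. Lipschitz bounds for sufficiently integrable data, in a range of exponents $p$, were obtained by Benatti and Violo \cite{bv25} in the wider setting of RCD spaces. In the smooth setting we get the full potential estimate.

\begin{theorem}[Potential estimate under a lower Ricci bound]\label{t.local}
Assume \eqref{growth} and \eqref{geo}. Let $U\subset X$ be open and let $u$ be a weak solution to \eqref{eq} in $U$ with datum $f\in L^\infty(U)$, satisfying \textnormal{(D)} or \textnormal{(N)} on $U\cap\partial X$. Then $u$ is locally Lipschitz in $U$, and
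\begin{equation}\label{local}
g(|Du(x)|)\le c\,\II^f(x,R)+c\fint_{B_R(x)}g(|Du|)\dm
\end{equation}
holds at every Lebesgue point $x$ of $|Du|$, whenever $B_R(x)\subset U$ and $R\le\diam(X)/2$. The constant $c$ depends only on $n,\alpha,\beta$ and on an upper bound for $KR^2$.
\end{theorem}

\begin{theorem}[Global estimate]\label{t.global}
Assume \eqref{growth} and \eqref{geo}, with $X$ compact of diameter $d$. Let $u$ be a weak solution to \eqref{eq} in $X$ with datum $f\in L^\infty(X)$, satisfying \textnormal{(D)} or \textnormal{(N)}. Then
\[
g(|Du(x)|)\le c\,\II^f(x,2d)\qquad\text{for a.e.\ }x\in X,
\]
where $c$ depends only on $n,\alpha,\beta$ and on an upper bound for $Kd^2$.
\end{theorem}

The boundedness of $f$ is a qualitative assumption and does not enter the constants. Neither do the injectivity radius, the volume, or the sectional curvature. For $X=\R^n$, Theorem \ref{t.local} gives one proof of \eqref{interior} for all the operators in \eqref{eq}--\eqref{growth}, with no distinction between the singular and the degenerate case. We only treat scalar equations, since Lemma \ref{l.trunc} below has no direct analogue for systems.

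\subsection{Calibrating a gain against a loss}
A related iteration appears in the work of De Filippis and Mingione \cite{dfm26} on the Born--Infeld equation. In \cite[Sections 12--13]{dfm26} they bound a scalar function of $|Du|$, which is a subsolution to a linear equation, by means of a sequence of levels. The increments are not prescribed in advance. They are calibrated on the current state of the iteration, in such a way that their sum is controlled by a borderline norm of the datum. No information on the oscillation of $Du$ is used, which is what \eqref{question} asks for. The scheme has its roots in \cite{km94}; see also \cite{min11,bm20}. However, it uses the datum through $\mu^2$, and this is what costs a logarithm in the plane.

Our linear use of the datum also has a parallel in \cite{dfm26}. In their proof of anti-peeling \cite[Section 6]{dfm26}, the datum is only integrated against a truncated difference between the solution and a comparison map, and the outcome is weighed against a gain coming from that map. Here we switch the datum on one annulus at a time, moving towards the point $x$. Two consecutive solutions $v$ and $w$ solve the homogeneous equation near $x$, and their data differ by a mass $\nu$. When $K=0$ we prove that
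\begin{equation}\label{key}
\sup_{B_{r/2}}g(|Dw|)\le\sup_{B_{2r}}g(|Dv|)+c\,\frac{r\nu}{\mm(B_r)}.
\end{equation}
The coefficient of the first term on the right is exactly one, so \eqref{key} can be summed over the scales.

The difficulty in \eqref{key} is that the equation may degenerate where $|Dv|$ is small. Normalize $\sup|Dv|$ to one, let $\FF$ be the normalized mass, and let $\ZZ$ be the proportion of $B_r$ on which $|Dv|<1/2$. Passing from $v$ to $w$ raises the level by $\sqrt{\FF(\FF+\ZZ)}$, which is not linear in $\FF$. On the other hand, the weak Harnack inequality lowers the level of $v$ by a multiple of $\ZZ$. Once the level is calibrated on $\ZZ$, Young's inequality leaves only $\FF$. This single inequality takes the place of the alternative between degenerate and nondegenerate regimes of \cite{dib83,km13}.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{prelim} contains the notation and the classical results we rely on.
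\item In Section \ref{sub} we show that the energy density of a solution to the homogeneous equation is a subsolution, up to the boundary. This is the only place where the curvature enters the equation.
\item In Section \ref{comp} we prove the comparison estimate with error $\sqrt{\FF(\FF+\ZZ)}$.
\item Section \ref{step} contains the proof of \eqref{key}, which is iterated in Section \ref{apriori}.
\item In Sections \ref{approx} and \ref{convex} we remove the auxiliary smoothness assumptions and prove the results stated above.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Notation}
A radius $R$ and a number $\kappa\ge KR^2$ are always understood, and all balls have radius at most $4R$. We denote by $c\ge1$ a constant depending only on $n,\alpha,\beta,\kappa$, which may change from line to line. Constants written $c_0,c_1$ are positive and have the same dependence. We set
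\[
G(t):=\int_0^tg(\tau)\dd\tau,\qquad\Phi:=G\circ g^{-1},\qquad\theta:=\frac{1+\beta}{\alpha},\qquad\gamma:=\frac1{4\theta}\le\frac\alpha8,
\]
and
\[
h_u:=G(|Du|),\qquad\|\varphi\|_{\gamma,B}:=\Big(\fint_B|\varphi|^\gamma\dm\Big)^{1/\gamma},\qquad\av(u;B):=\Phi^{-1}\big(\|h_u\|_{\gamma,B}\big).
\]
We call $h_u$ the energy density of $u$. As usual, $f^*$ is the nonincreasing rearrangement of $|f|$, $f^{**}(t):=t^{-1}\int_0^tf^*$, and $\|f\|_{L(n,1)}:=\int_0^\infty t^{1/n-1}f^*(t)\dd t$.

\subsection{Growth and monotonicity}
By \eqref{growth}, for $\lambda\ge1$ and $t\ge0$ we have
\begin{equation}\label{gG}
\begin{gathered}
\lambda^\alpha g(t)\le g(\lambda t)\le\lambda^\beta g(t),\qquad\lambda G(t)\le G(\lambda t)\le\lambda^{1+\beta}G(t),\\
G(t)\le tg(t)\le(1+\beta)G(t),
\end{gathered}
\end{equation}
and therefore
\begin{equation}\label{Phi}
\Phi(\lambda t)\le\lambda^\theta\Phi(t),\qquad\Phi^{-1}(\lambda t)\le\lambda^\beta\Phi^{-1}(t).
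\end{equation}
For $N>0$, the first inequality in \eqref{Phi} gives $h_u^\gamma\le\Phi(N)^\gamma\,(1+g(|Du|)/N)$. Taking as $N$ the average of $g(|Du|)$ on $B$, we find
\begin{equation}\label{aver}
\av(u;B)\le c\fint_Bg(|Du|)\dm .
\end{equation}
At a point $\xi\ne0$, with $t=|\xi|$, the differential of $A$ is
\begin{equation}\label{dA}
\partial A(\xi)=\frac{g(t)}{t}\mathcal A(\xi),\qquad\mathcal A(\xi):=\mathrm{Id}+\Big(\frac{tg'(t)}{g(t)}-1\Big)\frac{\xi\otimes\xi}{t^2},
\end{equation}
and the eigenvalues of $\mathcal A(\xi)$ lie in $[\alpha,\beta]$. Let $\sigma:=|\xi|+|\zeta|$. On the quarter of the segment $[\xi,\zeta]$ next to the longer endpoint, the modulus lies in $[\sigma/4,\sigma]$. Integrating \eqref{dA} along the segment we get
\begin{equation}\label{mono}
e(\xi,\zeta):=\langle A(\zeta)-A(\xi),\zeta-\xi\rangle\ge\frac{\alpha}{4^{\beta+1}}\,\frac{g(\sigma)}{\sigma}\,|\zeta-\xi|^2 .
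\end{equation}

\subsection{Geometry and Moser's estimates}
A manifold as in \eqref{geo} is a geodesic space satisfying the curvature-dimension condition $\mathrm{CD}(-K,n)$; see \cite{han20} for the case $\partial X\ne\varnothing$. Hence the Bishop--Gromov inequality gives
\begin{equation}\label{doubling}
\mm(B_r(x))\le c\,(r/\varrho)^n\,\mm(B_\varrho(x)),\qquad0<\varrho\le r.
\end{equation}
Moreover, the $(1,1)$-Poincar\'e inequality holds on balls \cite{raj12}, with the same ball on both sides \cite[Section 9]{hk00}. We use it in the form
\begin{equation}\label{poincare}
\fint_{B_r}|\varphi|\dm\le cr\fint_{B_r}|D\varphi|\dm,
\end{equation}
valid for every $\varphi\in W^{1,1}(B_r)$ that vanishes on at least half of $B_r$. For convex subsets of $\R^n$ both facts are elementary.

Let $\mathcal A$ be a measurable field of symmetric endomorphisms with eigenvalues in $[\alpha,\beta]$. A locally Lipschitz function $\varphi$ is a \emph{subsolution} in a ball $B$ if $\int\langle\mathcal AD\varphi,D\eta\rangle\dm\le0$ for every Lipschitz $\eta\ge0$ with compact support in $B$. We stress that $\eta$ is not required to vanish on $\partial X$. We call $\varphi$ a \emph{supersolution} if $-\varphi$ is a subsolution. The positive part of a subsolution is a subsolution.

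\begin{lemma}[Moser's estimates]\label{l.moser}
Assume \eqref{geo} and let $\varphi\ge0$.
\begin{itemize}
\item[(i)] If $\varphi$ is a subsolution in $B_r$, then $\sup_{B_{r/2}}\varphi\le c\|\varphi\|_{\gamma,B_r}$.
\item[(ii)] If $\varphi$ is a supersolution in $B_{2r}$, then $\fint_{B_{3r/2}}\varphi\dm\le c\inf_{B_{3r/2}}\varphi$.
\end{itemize}
\end{lemma}

These are the local maximum principle and the weak Harnack inequality \cite[Theorems 8.17--8.18]{gt01}. It is well known that their proof only needs \eqref{doubling} and \eqref{poincare}; see \cite[Chapters 2 and 5]{sc02} and \cite[Chapters 8--9]{bb11}. The exponent $1$ in (ii) will be essential. It is admissible because Moser's iteration reaches every exponent below the gain $\chi>1$ in the Sobolev embedding $W^{1,2}\subset L^{2\chi}$.

\subsection{Solutions}\label{solutions}
Let $U\subset X$ be open. In case (N), which includes the case $\partial X=\varnothing$, a test function is a function in the Orlicz--Sobolev space $W^{1,G}$ with compact support in $U$. In case (D) we also require that it has zero trace on $\partial X$. A \emph{weak solution} with datum $f$ is a function $u\in W^{1,G}_{\rm loc}(U)$, with zero trace on $U\cap\partial X$ in case (D), such that
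\[
\int_U\langle A(Du),D\varphi\rangle\dm=\int_Uf\varphi\dm
\]
for every test function $\varphi$. In a convex domain $\Omega$, the solution and the test functions belong to $W_0^{1,G}(\Omega)$ in case (D), and to $W^{1,G}(\Omega)$ in case (N). The boundary condition is fixed once and for all. We say that $u$ is \emph{$A$-harmonic} in $U$ if it is a weak solution with $f=0$.

We call $g$ \emph{regular} if it satisfies \eqref{growth}, is smooth, and is linear near $0$ and near $\infty$. In this case $W^{1,G}=W^{1,2}$ locally, and the equation is smooth and uniformly elliptic. By the classical theory, weak solutions with bounded data are then of class $C^1$, and $A$-harmonic functions are smooth, up to $U\cap\partial X$; see \cite[Chapters 4 and 10]{lu68} and \cite{lie88}. We use these facts only qualitatively.

For a ball $B=B_\varrho(x)$ with $\varrho\le\diam(X)/4$, we denote by $\mathcal V(B)$ the closure in $W^{1,2}(X)$ of the Lipschitz test functions supported in $B$. The set $B_{3\varrho/2}(x)\setminus B$ has positive measure, so a Poincar\'e inequality holds on $\mathcal V(B)$. If $g$ is regular, Direct Methods therefore give a unique solution in $B$ with prescribed bounded datum in each class $\varphi+\mathcal V(B)$, $\varphi\in W^{1,2}(B)$.

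\section{The energy density is a subsolution}\label{sub}

In this section $g$ is regular. The interior part of the next lemma goes back to Uhlenbeck \cite{uhl77}. The sign of the boundary term is the one exploited in \cite{maz09,cm11}.

\begin{lemma}\label{l.bochner}
Let $w$ be $A$-harmonic in $U$, and set $\mathcal A:=\mathcal A(Dw)$, with $\mathcal A(0):=\mathrm{Id}$. Then
\[
\diver(\mathcal ADh_w)\ge-(1+\beta)Kh_w\quad\text{in }U,\qquad\langle\mathcal ADh_w,\nn\rangle\le0\quad\text{on }U\cap\partial X.
\]
\end{lemma}

\begin{proof}
Put $Y:=Dw$, $a:=g(|Y|)/|Y|$ and $V:=aY=A(Dw)$. These objects are smooth, and so is $h_w$. Let $H:=\nabla Y$ be the Hessian of $w$. By \eqref{dA} we have $\nabla V=a\mathcal AH$. Since $Dh_w=aHY$, it follows that
\[
\nabla_YV=\mathcal ADh_w .
\]
The Ricci identity and the equation $\diver V=0$ give
\[
\diver(\nabla_YV)=Y(\diver V)+\tr(\nabla V\circ\nabla Y)+\Ric(Y,V)=a\tr(\mathcal AH^2)+a\Ric(Y,Y).
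\]
The trace is nonnegative, and $a|Y|^2\le(1+\beta)h_w$ by \eqref{gG}. This proves the first inequality.

Let $\mathrm{II}(\xi,\xi)=\langle\nabla_\xi\nn,\xi\rangle\ge0$ be the second fundamental form of $\partial X$. In case (N) the fields $Y$ and $V$ are tangent to $\partial X$. Differentiating $\langle V,\nn\rangle=0$ along $Y$ gives
\[
\langle\nabla_YV,\nn\rangle=-a\,\mathrm{II}(Y,Y)\le0 .
\]
In case (D) we have $Y=(\partial_\nn w)\nn$ on $\partial X$, hence $0=\diver V=\langle\nabla_\nn V,\nn\rangle+a(\partial_\nn w)\tr\mathrm{II}$. Therefore
\[
\langle\nabla_YV,\nn\rangle=-a(\partial_\nn w)^2\tr\mathrm{II}\le0 .\qedhere
\]
\end{proof}

\begin{lemma}[Raising and lowering the level]\label{l.levels}
Let $\ell\ge0$.
\begin{itemize}
\item[(i)] If $w$ is $A$-harmonic in $B_r$, then
\[
\sup_{B_{r/2}}h_w\le(1+cKr^2)\ell+c\|(h_w-\ell)_+\|_{\gamma,B_r}.
\]
\item[(ii)] If $w$ is $A$-harmonic in $B_{2r}$ and $h_w\le\ell$ there, then
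\[
\sup_{B_r}h_w\le(1+cKr^2)\ell-c_0\fint_{B_r}(\ell-h_w)\dm .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We remove the zero order term by the usual device of adding a variable. The product $X\times\R$ satisfies \eqref{geo} in dimension $n+1$. Set
\[
\lambda:=\sqrt{(1+\beta)K},\qquad\tilde h(x,t):=h_w(x)\cosh(\lambda t).
\]
By Lemma \ref{l.bochner} and the divergence theorem, $\tilde h$ is a subsolution for the field $\mathcal A\oplus1$. Let $\omega:=\cosh(2\lambda r)-1\le cKr^2$, so that $h_w\le\tilde h\le(1+\omega)h_w$ for $|t|\le2r$. If $x_0$ is the centre of $B_r$, denote by $\tilde B_\varrho$ the ball of $X\times\R$ with radius $\varrho$ and centre $(x_0,0)$. Then
\[
B_{2\varrho/3}\times(-2\varrho/3,2\varrho/3)\subset\tilde B_\varrho\subset B_\varrho\times(-\varrho,\varrho),
\]
and these three sets have comparable measures by \eqref{doubling}.

For (i), apply Lemma \ref{l.moser}(i) in $\tilde B_r$ to the function $(\tilde h-(1+\omega)\ell)_+$, which is at most $(1+\omega)(h_w-\ell)_+$. Then set $t=0$. For (ii), apply Lemma \ref{l.moser}(ii) in $\tilde B_{2r}$ to the function $(1+\omega)\ell-\tilde h$, which is at least $\ell-h_w\ge0$. Use that $B_r\times(-r,r)\subset\tilde B_{3r/2}$, and again set $t=0$.
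\end{proof}

\section{A comparison estimate that records the degeneracy}\label{comp}

In this section $g$ only satisfies \eqref{growth}. Given $\nu\ge0$, we say that $v,w\in W^{1,G}(U)$ are \emph{$\nu$-close} in $U$ if
\begin{equation}\label{close}
\int_{U\cap\{w-v\in I\}}e(Dv,Dw)\dm\le\nu|I|\qquad\text{for every bounded open interval }I\subset\R .
\end{equation}
This relation is symmetric. It passes to subsets of $U$, because $e\ge0$. It is produced by the truncation argument of Boccardo and Gallou\"et \cite{bg89}.

\begin{lemma}\label{l.trunc}
Assume that
\[
\int_U\langle A(Dw)-A(Dv),D\varphi\rangle\dm=\int_Uf\varphi\dm
\]
for every $\varphi$ of the form $T(w-v)$, with $T$ bounded, Lipschitz and such that $T(0)=0$. Then $v$ and $w$ are $\|f\|_{L^1(U)}$-close in $U$.
\end{lemma}

\begin{proof}
Take $T(t):=\int_0^t\mathbf 1_I(\tau)\dd\tau$, and note that $|T|\le|I|$.
\end{proof}

The interval $I$ in \eqref{close} is arbitrary, so we may centre it at a median of $w-v$. This lets us work in an inner ball, where $Dv$ is bounded, and is the reason why no lower bound on $p>1$ will be needed.

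\begin{lemma}[Comparison]\label{l.comp}
Let $v,w$ be $\nu$-close in $B=B_r$. Let $M>0$ be such that
\[
|Dv|\le M\ \text{ a.e.\ in }B,\qquad\FF:=\frac{r\nu}{\mm(B)\,g(M)}\le1,
\]
and set $\ZZ:=\mm(B\cap\{|Dv|<M/2\})/\mm(B)$. Then
\begin{equation}\label{compest}
\|h_w-h_v\|_{\gamma,B}\le c\,G(M)\sqrt{\FF(\FF+\ZZ)}.
\end{equation}
\end{lemma}

\begin{proof}
If $\nu=0$, then $Dv=Dw$ by \eqref{mono}, so we assume $\nu>0$. Divide distances by $r$, the measure by $\mm(B)$, and the functions $v,w$ by $Mr$, and replace $g(t)$ with $g(Mt)/g(M)$. This leaves \eqref{growth} and \eqref{poincare} unchanged and reduces us to the case
\[
r=\mm(B)=M=g(1)=1,\qquad\nu=\FF .
\]
Note that now $G(1)\ge1/(1+\beta)$.

\emph{Step 1: Two pointwise inequalities.} Let $|\xi|\le1$, let $\zeta$ be arbitrary, and write $t:=|\zeta-\xi|$, $\sigma:=|\xi|+|\zeta|$ and $e:=e(\xi,\zeta)$. We claim that
\begin{align}
t&\le c\,\big(e^{1/2}+e^{1/(1+\alpha)}\big)+3\cdot\mathbf 1_{\{|\xi|<1/2\}},\label{p1}\\
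\big|G(|\zeta|)-G(|\xi|)\big|&\le c\,\big(e^{1/2}+e\big).\label{p2}
\end{align}
If $|\zeta|\ge2$, then $\sigma/3\le t\le\sigma$, and \eqref{mono} and \eqref{gG} give $t^{1+\alpha}\le\sigma g(\sigma)\le ce$. If $|\zeta|<2$, then $t\le\sigma\le3$. If in addition $|\xi|\ge1/2$, then $\sigma\ge1/2$ and \eqref{mono} gives $t^2\le ce$. This proves \eqref{p1}. It also shows that $\sigma g(\sigma)\le c(1+e)$ in all cases. Hence, again by \eqref{mono},
\[
\big|G(|\zeta|)-G(|\xi|)\big|\le g(\sigma)t\le c\sqrt{e\,\sigma g(\sigma)}\le c\sqrt{e(1+e)},
\]
and \eqref{p2} follows.

\emph{Step 2: The oscillation of $w-v$.} From now on $e:=e(Dv,Dw)$, and all sets are understood as subsets of $B$. Let $y$ be the difference between $w-v$ and one of its medians in $B$. For $\tau>0$, \eqref{close} gives
\begin{equation}\label{band}
\int_{\{|y|<\tau\}}e\dm\le2\FF\tau .
\end{equation}
Each of the functions $\min\{y_\pm,\tau\}$ vanishes on at least half of $B$. By \eqref{poincare}, \eqref{p1}, H\"older's inequality and \eqref{band},
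\[
\tau\,\mm(\{|y|\ge\tau\})\le c\int_{\{|y|<\tau\}}|Dy|\dm\le c\,\big[(\FF\tau)^{1/2}+(\FF\tau)^{1/(1+\alpha)}+\ZZ\big].
\]
We choose $\tau:=L(\FF+\ZZ)$ with $L\ge1$. Since $\FF\le1$ and $\alpha\le1$, we have
\[
\frac{\FF}{\tau}\le\frac1L,\qquad\frac{\FF}{\tau^\alpha}\le\frac{\FF^{1-\alpha}}{L^\alpha}\le\frac1{L^\alpha},\qquad\frac{\ZZ}{\tau}\le\frac1L .
\]
Therefore
\begin{equation}\label{osc}
\mm(\{|y|\ge\tau\})\le c\,\big[L^{-1/2}+L^{-\alpha/(1+\alpha)}+L^{-1}\big]\le cL^{-\alpha/2}.
\end{equation}

\emph{Step 3: Conclusion.} Let $E:=\sqrt{\FF(\FF+\ZZ)}\le\sqrt2$, so that $\FF\tau=LE^2$. By \eqref{osc}, \eqref{band} and Chebyshev's inequality,
\[
\mm(\{e^{1/2}>LE\})\le\mm(\{|y|\ge\tau\})+\frac{2\FF\tau}{L^2E^2}\le cL^{-\alpha/2}\qquad\text{for every }L\ge1 .
\]
As $2\gamma\le\alpha/4$, integration in $L$ gives $\|e^{1/2}\|_{\gamma,B}\le cE$ and $\|e\|_{\gamma,B}\le cE^2\le cE$. Now \eqref{compest} follows from \eqref{p2}.
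\end{proof}

\section{The calibrated step}\label{step}

We now prove \eqref{key}, for any $K\ge0$.

\begin{proposition}[Linear increment of the level]\label{p.step}
Let $g$ be regular. Let $v$ be $A$-harmonic in $B_{2r}$, let $w$ be $A$-harmonic in $B_r$, and assume that $v$ and $w$ are $\nu$-close in $B_r$. Then
\begin{equation}\label{stepest}
\sup_{B_{r/2}}g(|Dw|)\le(1+cKr^2)\sup_{B_{2r}}g(|Dv|)+c\,\frac{r\nu}{\mm(B_r)}.
\end{equation}
\end{proposition}

\begin{proof}
Define $M$ by
\[
g(M):=\sup_{B_{2r}}g(|Dv|)+\frac{r\nu}{\mm(B_r)}.
\]
If $M=\infty$ there is nothing to prove, and if $M=0$ then $Dw=Dv=0$ in $B_r$. So let $0<M<\infty$. The assumptions of Lemma \ref{l.comp} hold in $B_r$, and we take $\FF$ and $\ZZ$ from there.

\emph{Step 1: The gain.} Where $|Dv|<M/2$ we have $G(M)-h_v\ge G(M)/2$, by \eqref{gG}. Lemma \ref{l.levels}(ii), applied to $v$ at the level $G(M)$, gives
\begin{equation}\label{gain}
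\ell:=\sup_{B_r}h_v\le G(M)\big(1+cKr^2-c_1\ZZ\big),\qquad c_1:=c_0/2 .
\end{equation}

\emph{Step 2: The loss.} We apply Lemma \ref{l.levels}(i) to $w$ at the lowered level $\ell$. In $B_r$ we have $(h_w-\ell)_+\le|h_w-h_v|$, so \eqref{compest} gives
\begin{equation}\label{loss}
\sup_{B_{r/2}}h_w\le(1+cKr^2)\ell+c\,G(M)\big(\FF+\sqrt{\FF\ZZ}\big).
\end{equation}

\emph{Step 3: The balance.} By Young's inequality, the term $c\sqrt{\FF\ZZ}$ in \eqref{loss} is at most $c_1\ZZ+c^2\FF/c_1$. Inserting \eqref{gain} in \eqref{loss}, the terms in $\ZZ$ cancel and we obtain
\[
\sup_{B_{r/2}}h_w\le G(M)\big(1+cKr^2+c\FF\big).
\]
We apply $\Phi^{-1}$ and use \eqref{Phi}. Since $\FF\le1$ and $Kr^2\le c$,
\[
\sup_{B_{r/2}}g(|Dw|)\le g(M)\big(1+cKr^2+c\FF\big)^\beta\le g(M)\big(1+cKr^2+c\FF\big).
\]
This is \eqref{stepest}, because $g(M)\FF=r\nu/\mm(B_r)$.
\end{proof}

\section{A priori potential estimates}\label{apriori}

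In this section $g$ is regular. We first need a bound for the initial level.

\begin{lemma}\label{l.start}
Let $w$ be $A$-harmonic in $B_r=B_r(x_0)$, and let $u$ and $w$ be $\nu$-close in $B_r$. Then
\[
\sup_{B_{r/2}}g(|Dw|)\le c\,\av(u;B_r)+c\,\frac{r\nu}{\mm(B_r)}.
\]
\end{lemma}

\begin{proof}
Let $P:=r\nu/\mm(B_r)$. For $z\in B_{3r/4}$ set
\[
\delta(z):=\frac34-\frac{\operatorname{dist}(z,x_0)}{r},\qquad\mathcal S:=\sup_{B_{3r/4}}\delta^{n/\gamma}h_w .
\]
The number $\mathcal S$ is finite, since $w$ is smooth in $B_r$. Fix $z\in B_{3r/4}$, and write $\delta:=\delta(z)$, $\varrho:=\delta r/2$ and $B:=B_\varrho(z)$. Then $B\subset B_{3r/4}$ and $\delta(\cdot)\ge\delta/2$ on $B$. Moreover, $\mm(B_r)\le c\delta^{-n}\mm(B)$ by \eqref{doubling}. Given $\varepsilon\in(0,1)$, define $M$ by
\[
g(M):=\max\Big\{\sup_Bg(|Dw|),\ \frac{\varrho\nu}{\varepsilon^2\mm(B)}\Big\}.
\]
By \eqref{Phi} and the inequality $\theta\le1/\gamma$,
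\[
G(M)\le\sup_Bh_w+\Phi\big(c\,\varepsilon^{-2}\delta^{-n}P\big)\le c\,\delta^{-n/\gamma}\big[\mathcal S+\varepsilon^{-2\theta}\Phi(P)\big].
\]
If $M=0$, then $h_w(z)=0$. Otherwise we apply Lemma \ref{l.comp} in $B$, with $w$ as the function with bounded gradient. Here $\FF\le\varepsilon^2$ and $\ZZ\le1$, so $\|h_u-h_w\|_{\gamma,B}\le c\,\varepsilon G(M)$. Lemma \ref{l.levels}(i) with $\ell=0$ then gives
\begin{align*}
h_w(z)&\le c\|h_u\|_{\gamma,B}+c\,\varepsilon G(M)\\
&\le c\,\delta^{-n/\gamma}\big[\|h_u\|_{\gamma,B_r}+\varepsilon\mathcal S+\varepsilon^{-2\theta}\Phi(P)\big],
\end{align*}
with $c$ independent of $\varepsilon$. We multiply by $\delta^{n/\gamma}$, take the supremum over $z$, and choose $\varepsilon=1/(2c)$. This yields $\mathcal S\le c\|h_u\|_{\gamma,B_r}+c\,\Phi(P)$. Since $\delta(\cdot)\ge1/4$ on $B_{r/2}$, the lemma follows from \eqref{Phi}.
\end{proof}

\begin{proposition}\label{p.apriori}
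Let $R\le\diam(X)/2$, and let $u$ be a weak solution in $B_R(x_0)$ with bounded datum $f$. Then
\begin{equation}\label{aprest}
g(|Du(x_0)|)\le c\,\II^f(x_0,R)+c\,\av\big(u;B_{R/2}(x_0)\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Switching on the datum.} For $j\ge0$ set
\[
\varrho_j:=4^{-j}R/2,\qquad B^j:=B_{\varrho_j}(x_0),\qquad\nu_j:=\int_{B^j}|f|\dm,\qquad P_j:=\frac{\varrho_j\nu_j}{\mm(B^j)}.
\]
By \eqref{doubling}, $P_j\le c\int_{\varrho_j}^{2\varrho_j}\fint_{B_\varrho(x_0)}|f|\dm\dd\varrho$. The intervals $(\varrho_j,2\varrho_j)$ are disjoint and contained in $(0,R)$, so
\begin{equation}\label{sum}
\sum_{j\ge0}P_j\le c\,\II^f(x_0,R).
\end{equation}
Let $u_j\in u+\mathcal V(B^0)$ be the solution in $B^0$ with datum $f\mathbf 1_{B^0\setminus B^j}$. Then $u_j$ is $A$-harmonic in $B^j$. The differences $u_{j+1}-u_j$ and $u-u_j$ belong to $\mathcal V(B^0)$, and so do their Lipschitz truncations. The corresponding data differ by at most $|f|\mathbf 1_{B^j}$. By Lemma \ref{l.trunc}, $u_j$ is $\nu_j$-close in $B^0$ both to $u_{j+1}$ and to $u$.

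\emph{Step 2: Iteration.} Define the finite levels
\[
S_j:=\sup_{B_{\varrho_j/2}(x_0)}g(|Du_j|).
\]
Lemma \ref{l.start} gives $S_0\le c\,\av(u;B^0)+cP_0$. Next, we apply Proposition \ref{p.step} with $v=u_j$, $w=u_{j+1}$ and $r=\varrho_{j+1}=\varrho_j/4$. Using \eqref{doubling} and $KR^2\le\kappa$, we get
\[
S_{j+1}\le(1+c\,16^{-j})S_j+cP_j .
\]
The product of the factors $1+c\,16^{-j}$ converges. Hence, by \eqref{sum},
\begin{equation}\label{Sinf}
S:=\sup_{j\ge0}S_j\le c\,\av(u;B^0)+c\,\II^f(x_0,R).
\end{equation}

\emph{Step 3: Back to $u$.} Take any $M$ with $g(M)>S$. We apply Lemma \ref{l.comp} to $u_j$ and $u$ in the ball $B_{\varrho_j/2}(x_0)$. This is possible for large $j$, because $\FF\le c\varrho_j\|f\|_{L^\infty}/g(M)\to0$. As $h_{u_j}\le G(M)$ in that ball, we find
\[
\inf_{B_{\varrho_j/2}(x_0)}\big(h_u-G(M)\big)_+\le\|h_u-h_{u_j}\|_{\gamma,B_{\varrho_j/2}(x_0)}\longrightarrow0 .
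\]
Since $h_u$ is continuous, $|Du(x_0)|\le M$. Therefore $g(|Du(x_0)|)\le S$, and \eqref{aprest} follows from \eqref{Sinf}.
\end{proof}

\section{Approximation, and Theorems \ref{t.local} and \ref{t.global}}\label{approx}

\subsection{Proof of Theorem \ref{t.local}}
Fix a ball $B_R=B_R(x_0)$ as in the statement. We shall prove that $u$ is Lipschitz near $x_0$ and that, if $x_0$ is a Lebesgue point of $|Du|$, then
\begin{equation}\label{strong}
g(|Du(x_0)|)\le c\,\II^f(x_0,R)+c\,\av(u;B_{R/8}).
\end{equation}
Estimate \eqref{local} then follows from \eqref{aver} and \eqref{doubling}.

\emph{Step 1: Regular operators.} The function $\psi(\tau):=\log g(\mathrm e^\tau)$ satisfies $\alpha\le\psi'\le\beta$. Choose smooth functions $\psi_k$ such that $\psi_k(0)=\psi(0)$, $\alpha\le\psi_k'\le\beta$, $\psi_k'=1$ outside a compact set, and $\psi_k'\to\psi'$ locally uniformly. This is possible because $\alpha\le1\le\beta$. The functions $g_k(t):=\exp\psi_k(\log t)$ are regular, satisfy \eqref{growth}, and converge to $g$ locally uniformly on $[0,\infty)$. We denote by $A_k,G_k,\av_k$ the corresponding objects.

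Let $W:=B_{3R/4}$. Choose Lipschitz functions $\varphi_k\to u$ in $W^{1,G}(W)$, vanishing on $\partial X$ in case (D). After replacing $\{g_k\}$ with a subsequence, we may assume that $\int_W|G_k(|D\varphi_k|)-G(|D\varphi_k|)|\dm\to0$. Set
\[
J_k(\varphi):=\int_W\big[G_k(|D\varphi|)-f\varphi\big]\dm,
\]
and define $J$ in the same way with $G$. Let $u_k$ minimize $J_k$ in $\varphi_k+\mathcal V(B_{R/2})$. Then $u_k$ solves the equation with operator $A_k$ and datum $f$ in $B_{R/2}$, and
\begin{equation}\label{limsup}
\limsup_{k\to\infty}J_k(u_k)\le\lim_{k\to\infty}J_k(\varphi_k)=J(u).
\end{equation}

\emph{Step 2: Identification of the limit.} By \eqref{gG} we have $G_k(t)\ge g(1)t^{1+\alpha}/(1+\beta)$ for $t\ge1$. Hence \eqref{limsup} and Poincar\'e's inequality bound $\int_WG_k(|Du_k|)\dm$ and the norm of $u_k$ in $W^{1,1+\alpha}(W)$. A subsequence converges weakly in this space to a function $\bar u$. It agrees with $u$ outside $B_{R/2}$, and it has zero trace on $\partial X$ in case (D).

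For $T>0$ let $G^T(t):=\int_0^tg(\min\{\tau,T\})\dd\tau$, and define $G_k^T$ likewise. These functions are convex, $G_k^T\le G_k$, and $|G_k^T(t)-G^T(t)|\le t\sup_{[0,T]}|g_k-g|$. By lower semicontinuity,
\[
\int_WG^T(|D\bar u|)\dm\le\liminf_{k\to\infty}\int_WG_k(|Du_k|)\dm .
\]
Letting $T\to\infty$ and using \eqref{limsup}, we get $J(\bar u)\le J(u)$. Now $\bar u-u$ is a test function for the equation solved by $u$, so strict convexity gives $\bar u=u$.

\emph{Step 3: Convergence of the gradients.} We apply Proposition \ref{p.apriori} to $u_k$ in the balls $B_{R/4}(x)$ with $x\in B_{R/4}$. Together with the energy bound, this shows that $|Du_k|$ is bounded in $B_{R/4}$, uniformly in $k$. Thus $u$ is Lipschitz in $B_{R/4}$, and $u_k\to u$ uniformly there.

Let $\eta\ge0$ be Lipschitz, with compact support in $B_{R/4}$ and equal to $1$ on $B_{R/8}$. Testing the equation of $u_k$ with $\eta(u_k-u)$ gives
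\[
\int\eta\,\langle A_k(Du_k),Du_k-Du\rangle\dm\to0 .
\]
Since $A_k\to A$ uniformly on bounded sets and $Du_k\to Du$ weakly, we deduce that $\int\eta\,e(Du,Du_k)\dm\to0$. By \eqref{mono}, along a subsequence $Du_k\to Du$ a.e.\ in $B_{R/8}$. By bounded convergence, $\av_k(u_k;B_{R/8})\to\av(u;B_{R/8})$.

\emph{Step 4: Conclusion.} For $x\in B_{R/16}$, Proposition \ref{p.apriori} in $B_{R/16}(x)$, \eqref{doubling} and \eqref{Phi} give
\[
g_k(|Du_k(x)|)\le c\,\II^f(x,R/16)+c\,\av_k(u_k;B_{R/8}).
\]
In the limit, the same inequality holds for $g$ and $u$ at a.e.\ $x\in B_{R/16}$. Since $f$ is bounded, the function $x\mapsto\II^f(x,R/16)$ is continuous, by dominated convergence. Letting $x\to x_0$ we obtain \eqref{strong}. \qed

\subsection{Proof of Theorem \ref{t.global}}
Let $\nu:=\|f\|_{L^1(X)}$. We may assume that $\nu>0$. By Lemma \ref{l.trunc}, $u$ and $0$ are $\nu$-close in $X$. We apply Lemma \ref{l.comp} in $B_{2d}(x)=X$, with $v=0$, $w=u$ and $g(M)=2d\nu/\mm(X)$. Then $\FF=\ZZ=1$, and we get $\|h_u\|_{\gamma,X}\le cG(M)$. By \eqref{doubling} and \eqref{Phi},
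\[
\av\big(u;B_{d/16}(x)\big)\le c\,\av(u;X)\le c\,\frac{d\nu}{\mm(X)}=c\int_d^{2d}\fint_{B_\varrho(x)}|f|\dm\dd\varrho .
\]
The theorem follows from \eqref{strong} with $R=d/2$. \qed

\section{Theorem \ref{t.convex} and Corollary \ref{c.cm}}\label{convex}

For a measure $\mu$ on $\overline\Omega$ we write $I_1\mu(x):=\int|x-y|^{1-n}\,\mathrm d|\mu|(y)$. We also set $d:=\diam\Omega$ and $\Lambda(\Omega):=d^n/|\Omega|$.

\subsection{Proof of Theorem \ref{t.convex}}
\emph{Step 1: Smooth domains and bounded data.} If $\partial\Omega$ is smooth, then $X=\overline\Omega$ satisfies \eqref{geo} with $K=0$, and its balls are Euclidean balls intersected with $\overline\Omega$. By convexity, $\mm(B_\varrho(x))\ge(\varrho/d)^n|\Omega|$ for $\varrho\le d$. For $f\in L^\infty(\Omega)$, Fubini's theorem gives
\[
\II^f(x,2d)\le\Lambda(\Omega)\int_0^d\frac1{\varrho^n}\int_{B_\varrho(x)}|f|\dd y\dd\varrho+\frac{d\,\|f\|_{L^1(\Omega)}}{|\Omega|}\le2\Lambda(\Omega)I_1f(x).
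\]
So \eqref{main} follows from Theorem \ref{t.global}.

\emph{Step 2: General convex domains and bounded data.} Choose smooth, bounded, convex domains $\Omega_k\supset\overline\Omega$ converging to $\Omega$ in the Hausdorff distance. Extend $f$ by zero and let $u_k$ solve the problem in $\Omega_k$. In case (N) we normalize $u$ and $u_k$ so that they have zero mean on $\Omega$. By Step 1,
\begin{equation}\label{ukbound}
|Du_k|\le g^{-1}\big(c\,\Lambda(\Omega_k)I_1f\big)\qquad\text{a.e.\ in }\Omega_k .
\end{equation}
The functions $u_k$ are thus equi-Lipschitz. A subsequence converges uniformly on $\overline\Omega$ to a Lipschitz function $\bar u$, which vanishes on $\partial\Omega$ in case (D).

Let $J_\Omega(\varphi):=\int_\Omega[G(|D\varphi|)-f\varphi]\dd x$. Take $\varphi\in C_0^\infty(\Omega)$ in case (D), and $\varphi\in C_0^\infty(\R^n)$ in case (N). By lower semicontinuity and the minimality of $u_k$,
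\[
J_\Omega(\bar u)\le\liminf_{k\to\infty}J_{\Omega_k}(u_k)\le\lim_{k\to\infty}J_{\Omega_k}(\varphi)=J_\Omega(\varphi).
\]
Such functions $\varphi$ are dense in the energy space, so $\bar u$ minimizes $J_\Omega$, and $\bar u=u$ by strict convexity. Since $Du_k\to Du$ weakly$^*$ in $L^\infty(\Omega)$ and $\Lambda(\Omega_k)\to\Lambda(\Omega)$, the bound \eqref{ukbound} passes to the limit and gives \eqref{main}.

\emph{Step 3: Limit solutions.} Let $f_k,u_k$ be as in Definition \ref{limit}. For $T>0$ we split the kernel as
\[
|x|^{1-n}=\min\{|x|^{1-n},T\}+\big(|x|^{1-n}-T\big)_+ .
\]
The first part is bounded and continuous, so its convolutions with $|f_k|$ converge pointwise and boundedly to its convolution with $|\mu|$. The $L^1(\R^n)$-norm of the second part tends to zero as $T\to\infty$, and the norms $\|f_k\|_{L^1}$ are bounded. It follows that $I_1f_k\to I_1\mu$ in $L^1(\Omega)$, hence almost everywhere along a subsequence. Estimate \eqref{main} holds for $u_k$ by Step 2, and we let $k\to\infty$.

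\emph{Step 4: Weak solutions with $\mu\in L^n(\Omega)$.} It suffices to show that $u$ is a limit solution. Take bounded functions $f_k\to\mu$ in $L^n(\Omega)$ and let $u_k$ be the corresponding solutions. In case (N), all data and solutions are taken with zero mean. Testing with $u_k$ and using the embedding $W^{1,1}\subset L^{n/(n-1)}$, we find
\[
\int_\Omega G(|Du_k|)\dd x\le C(\Omega)\|f_k\|_{L^n}\|Du_k\|_{L^1}.
\]
As $G$ is superlinear, $\|Du_k\|_{L^1}$ is bounded. Therefore
\[
\int_\Omega e(Du,Du_k)\dd x\le C(\Omega)\|f_k-\mu\|_{L^n}\|Du_k-Du\|_{L^1}\to0 .
\]
By \eqref{mono}, $Du_k\to Du$ almost everywhere along a subsequence. The convergence also holds in $L^1(\Omega)$, by the bound on $\int_\Omega G(|Du_k|)\dd x$. Hence $u_k\to u$ almost everywhere along a further subsequence. \qed

\subsection{Proof of Corollary \ref{c.cm}}
The rearrangement of the kernel $|x|^{1-n}$ is a dimensional multiple of $t^{1/n-1}$. The Hardy--Littlewood inequality then gives
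\[
\|I_1\mu\|_{L^\infty}\le c(n)\|\mu\|_{L(n,1)}\qquad\text{for every }n\ge2 .
\]
Since $L(n,1)\subset L^n$, estimate \eqref{stein} follows from \eqref{main}. For \eqref{rearr} we use O'Neil's convolution inequality \cite{on63}, which gives
\[
(I_1\mu)^*(t)\le c(n)\Big[t^{1/n}\mu^{**}(t)+\int_t^\infty\mu^*(\tau)\tau^{1/n}\frac{\dd\tau}{\tau}\Big].
\]
Both terms are controlled by the integral in \eqref{rearr}, because $\mu^*\le\mu^{**}$ and $\tau\mu^{**}(\tau)\ge t\mu^{**}(t)$ for $\tau\ge t$. Since $g$ is continuous and increasing, \eqref{rearr} follows from \eqref{main}. \qed

\end{document}
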